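\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\T{\mathbb{T}}
\def\H{\mathbb{H}}
\def\sm{\smallsetminus}
\def\one{\mathbf{1}}

\title[Instability of outer billiards]{Instability of Polygon Exchange Maps arising from Outer Billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The square of the outer billiards map about a convex polygon is an infinite polygon exchange map. When the polygon is quasi-rational, it is classical that every orbit is trapped in an annulus of uniformly bounded width. We prove the converse: for every other convex polygon, orbits cross annuli of arbitrarily large width, and they do so at a set of radii of density one. For a residual set of polygons, the width can be any prescribed sublinear function of the radius. In the hyperbolic plane, we show that almost every convex polygon has unbounded orbits. These results come from a theorem about arbitrary piecewise isometries, which extends the fact that invariant regions of an interval exchange are bounded by saddle connections.
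\end{abstract}
\maketitle

\section{Introduction}

Let $P$ be a convex polygon in the plane. For $x\notin P$, consider the ray from $x$ which touches $P$ and has $P$ on its right. Unless $x$ lies on one of finitely many rays, this ray touches $P$ in a single vertex $v$, and the {\em outer billiards map} is defined by $T(x)=2v-x$. Every point off a countable union of lines has a well defined bi-infinite orbit. The map $T^2$ is a piecewise translation, so it is a polygon exchange map with unbounded pieces.

The basic question about this system, due to Neumann and Moser \cite{Moser}, asks whether it is stable. Distant orbits circulate about $P$, roughly following the level sets of the norm
$$\|x\|=\max\{x\wedge(y-y')~:~y,y'\in P\},$$
where $\wedge$ denotes the determinant. During each revolution the norm changes by a bounded amount. We want to know whether these changes can accumulate.

The unit ball of this norm is a centrally symmetric polygon. List its vertices in counterclockwise order as $p_0,\ldots,p_{2m-1}$, and set
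\begin{equation}\label{eq:t}
t_k=\tfrac12\,p_k\wedge p_{k+1},\qquad t=(t_0,\ldots,t_{m-1})\in\R^m.
\end{equation}
The polygon $P$ is {\em quasi-rational} if all the ratios $t_j/t_k$ are rational. Examples are regular polygons and polygons with rational vertices. Vivaldi and Shaidenko \cite{VS}, Ko{\l}odziej \cite{Kol}, and Gutkin and Sim\'anyi \cite{GS} proved that quasi-rational polygons are stable. Our main result is that no other polygon is stable in the same sense. We say an orbit {\em crosses the annulus $[R,R']$} if it contains a point of norm less than $R$ and a point of norm greater than $R'$.

\begin{theorem}[Stability dichotomy]\label{thm:main}
Let $P$ be any convex polygon.
\begin{enumerate}
\item If $P$ is quasi-rational, there is a constant $C$ such that the norm varies by at most $C$ along every orbit.
\item If $P$ is not quasi-rational, then for every $H>0$ the set
$$\{R>0~:~\text{some orbit crosses the annulus $[R,R+H]$}\}$$
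has density one in $(0,\infty)$.
\end{enumerate}
\end{theorem}

Statement (1) is the classical theorem, and we include its short proof for completeness. Statement (2) is the new one. It involves no Diophantine or genericity hypothesis, and $P$ may have parallel sides. To our knowledge, instability was previously understood only for special families of quadrilaterals.

\begin{remark}\label{rem:trapezoid}
Statement (2) cannot be strengthened to say that every such polygon has an unbounded orbit. The trapezoid with vertices $(0,0)$, $(1,0)$, $(a,1)$, $(0,1)$, where $0<a<1$, has $t=\frac12(1,1-a,1)$. So it is not quasi-rational when $a$ is irrational. However, Genin showed that all orbits about a trapezoid are bounded \cite{Genin}.
\end{remark}

For a topologically typical polygon, the excursions are nearly as large as the radius.

\begin{theorem}[Generic instability]\label{thm:generic}
Let $n\geq4$, and let $\phi$ be a positive function with $\phi(R)/R\to0$ as $R\to\infty$. There is a residual set of convex $n$-gons for which the annulus $[R,R+\phi(R)]$ is crossed by an orbit for arbitrarily large values of $R$.
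\end{theorem}

It is expected that a typical Euclidean polygon has an unbounded orbit; see \cite{SchICM}. We do not prove this, and Remark \ref{rem:obstruction} identifies the obstacle. The obstacle is absent in the hyperbolic plane, where we obtain the full statement. There, outer billiards is defined in the same way, using the half-turn about the vertex $v$. As in the Euclidean case, each side of $P$ extends to a ray on which $T$ is undefined and to a ray on which $T^{-1}$ is undefined.

\begin{theorem}[Hyperbolic polygons]\label{thm:hyp}
Let $P\subset\H^2$ be a compact convex $n$-gon, $n\geq3$. Suppose the half-turns about its vertices generate the free product of $n$ groups of order two. Then almost every point on each ray where $T^{-1}$ is undefined has a well defined and unbounded forward orbit. The hypothesis holds for almost every $P$.
\end{theorem}

The same argument applies to the invertible rotations of two half-planes. Goetz and Quas proved that these maps have bounded orbits for rational angles and are conservative for irrational angles \cite{GQ}.

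\begin{theorem}[Two half-planes]\label{thm:GQ}
Let $c\in\C$ and let $\omega/\pi$ be irrational. Then the map $F(z)=e^{i\omega}(z+c+\operatorname{sgn}\operatorname{Im}z)$ has unbounded orbits. In fact, almost every point of the line $e^{i\omega}(\R+c)$ has a well defined and unbounded forward orbit.
\end{theorem}

\subsection{Connections in piecewise isometries}
We now state the general result behind these theorems. Let $X$ be a complete surface of constant curvature $0$ or $-1$, with finitely many components. A {\em piecewise isometry} of $X$ is a bijective local isometry
$$F:X\sm D\to X\sm D',$$
where $D$ and $D'$ are locally finite unions of closed geodesic segments. A polygon exchange map becomes an example when we place its polygons in the plane and extend by the identity. Orbits stop when they reach $D$, and points of $D'$ have no preimage. A {\em connection} is a finite orbit which starts on $D'$ and ends on $D$. A set $A$ is {\em invariant} if for all $x\notin D$ we have $x\in A$ if and only if $F(x)\in A$.

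Let $A$ be open, and let $p$ be an interior point of a geodesic segment whose two sides are labeled $+$ and $-$. We set $\chi^\pm(p)=1$ if $A$ contains an open half-disk centered at $p$ on the side $\pm$, and we set $\chi^\pm(p)=0$ otherwise. We say $A$ {\em jumps} at $p$ if $\chi^+(p)\neq\chi^-(p)$. On a segment, ``almost every'' always refers to arc length.

\begin{theorem}[Jumps occur along connections]\label{thm:jump}
Let $A$ be an open invariant set for a piecewise isometry. Suppose there is an open set $B$, possibly empty, such that $\overline B\subset A$, the boundary $\partial B$ has finite length, and $A\sm B$ is relatively compact. Then
$$\chi^+(p)=\chi^-(p)=\one_A(p)$$
for almost every $p\in D'$ with an infinite forward orbit, and for almost every $p\in D$ with an infinite backward orbit.
\end{theorem}

No regularity of $\partial A$ is assumed. This is essential, because we apply the theorem to unions of orbits about whose shape we know nothing.

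\subsection{Overview}
The proof of statement (2) of Theorem \ref{thm:main} has four steps.
\begin{enumerate}
\item Near norm $R$, outer billiards is modeled exactly by a polygon exchange map $F_\theta$ of a union of $2m$ cylinders. The parameter $\theta$ lies in the torus $\T^m=\R^m/\Z^m$ and equals $Rt$.
\item If no orbit of $F_\theta$ crosses a given annulus, there is an open invariant set separating the ends of the cylinders. Twice in each revolution, the map shears this set along lines parallel to a given side of $P$. One shear creates a net length of jumps, and the other removes it.
\item By Theorem \ref{thm:jump}, these jumps must be carried by connections. Some connection must therefore make an odd number of half revolutions.
\item Such connections confine $\theta$ to countably many hyperplanes. Unless $P$ is quasi-rational, this is a null subset of the closure of the line $\{Rt\}$.
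\end{enumerate}

\subsection{Background}
Unbounded orbits for outer billiards were first found by Schwartz for the Penrose kite \cite{Sch07}, and then for all irrational kites \cite{Sch09}. Dolgopyat and Fayad found them for the half-disk \cite{DF}. In the hyperbolic plane, all orbits escape when the polygon is large in a suitable sense \cite{DT}. On the other hand, all orbits about a regular right-angled polygon are periodic \cite{Tab}, so Theorem \ref{thm:hyp} needs some hypothesis.

The strips, the numbers $t_k$ and the necklaces used below go back to \cite{VS,Kol,GS}. Our cylinder maps are a version of the pinwheel map of Schwartz \cite{SchPin}, and the idea of compactifying the dynamics at infinity by a torus is also his \cite{Sch09}. The signed length of a boundary in a given direction is Hadwiger's invariant from the theory of scissors congruence. Kanel-Belov, Rukhovich, Timorin and Zgurskii used invariants of this kind to find aperiodic points for regular polygons \cite{KRTZ}.

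Hooper \cite{Hooper} studied a renormalizable family of rectangle exchange maps designed to share features with those coming from kites. He points out that few results apply to polygon exchange maps in general. One reason is an observation of Hubert: in contrast to interval exchanges, a first return map can have infinitely many pieces \cite[\S6.1]{GP}. The proof of Theorem \ref{thm:jump} follows Keane's argument for interval exchanges \cite{Keane}. In place of the number of discontinuities of a return map, we bound their total length.

\subsection{Outline}
Section \ref{sect:jump} proves Theorem \ref{thm:jump}. Section \ref{sect:none} applies it to maps with almost no connections, giving Theorems \ref{thm:hyp} and \ref{thm:GQ}. In section \ref{sect:model}, we construct the maps $F_\theta$. Section \ref{sect:cross} proves Theorem \ref{thm:main}, and section \ref{sect:generic} proves Theorem \ref{thm:generic}.

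\section{Invariant sets and connections}\label{sect:jump}

\begin{proof}[Proof of Theorem \ref{thm:jump}]
If $p\in A$ then $\chi^\pm(p)=1$, because $A$ is open. We may exchange the two sides, and we may replace $F$ by $F^{-1}$. So it suffices to show that almost every $p\in D'$ with $\chi^+(p)=1$ and an infinite forward orbit lies in $A$.

The set where $\chi^+=1$ is covered by countably many short closed segments $J\subset D'$ with the following property. For some $\delta>0$, the open perpendicular segments of length $\delta$ on the $+$ side of the interior of $J$ fill out an embedded open box $W$, and
$$\overline W\sm J\subset A.$$
Fix such a $J$. We call these perpendicular segments {\em fibers}. Define
$$U=W\cup B,\qquad K=\overline{(A\sm B)\cup W},\qquad \Gamma=(D\cap K)\cup\partial W\cup\partial B.$$
The set $K$ is compact, and $\Gamma$ has finite length.

The {\em run} of a point $x\in W$ consists of the points $F^n(x)$, $n\geq0$, which are defined and satisfy $F^j(x)\notin U$ for $1\leq j\leq n$. Runs lie in $K$ because $A$ is invariant. If $F^n(x)=F^{n'}(x')$ belongs to the runs of $x$ and $x'$ at these respective times, and $n\leq n'$, then $x=F^{n'-n}(x')\in W$. This forces $n=n'$ and $x=x'$. So runs are pairwise disjoint and have no repetitions. This has two consequences.

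First, the set of points of $W$ with an infinite run has area zero, since its images are disjoint subsets of $K$ of equal area.

Second, call $x\in W$ a {\em cut point} if its run meets $\Gamma$. The sets
$$\Xi_n=\{x\in W~:~\text{$F^n(x)$ is in the run of $x$ and in $\Gamma$}\}$$
are carried by local isometries onto disjoint subsets of $\Gamma$. So the set of cut points has finite one-dimensional Hausdorff measure. The projection $W\to J$ along fibers is $1$-Lipschitz, and therefore almost every fiber contains only finitely many cut points.

For almost every $p\in J$, we can thus choose an open interval $I$ in the fiber over $p$ with the following properties. It has $p$ as an endpoint, it contains no cut point, and it contains a point with a finite run. We claim that
\begin{equation}\label{eq:return}
F^n(I)\subset U\quad\text{for some $n\geq1$.}
\end{equation}
Suppose that $F^j(x)$ is in the run of $x$ for all $x\in I$, as is true when $j=0$. Then $F^j(I)$ lies in $K$ and misses $\Gamma$, so it misses $D$. Thus $F^{j+1}(I)$ is defined and connected. A point of $\partial U$ in $F^{j+1}(I)$ would lie in a run and in $\Gamma$, which is impossible. So $F^{j+1}(I)$ is either contained in $U$ or disjoint from $U$. In the second case we repeat the argument with $j+1$. The process stops because some run is finite. This proves \eqref{eq:return}.

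If $p$ has an infinite forward orbit, then $F^n$ is continuous at $p$, and so $F^n(p)\in\overline U$. Since $n\geq1$, the point $F^n(p)$ is not in $D'$. Hence
$$F^n(p)\in(\overline W\sm J)\cup\overline B\subset A.$$
By invariance, $p\in A$.
\end{proof}

\section{Maps without connections}\label{sect:none}

Throughout this section, $A_R$ denotes the union of all orbits which meet the complement of the closed disk of radius $R$ about a fixed base point. This set is open and invariant. Theorem \ref{thm:jump} applies to it, with $B$ the complement of the closed disk of radius $R+1$. The orbit of a point of $D'$ is just its forward orbit. So a point of $D'$ which lies in $A_R$ for every integer $R$ has an unbounded forward orbit.

\begin{proof}[Proof of Theorem \ref{thm:GQ}]
Here $D=\R$ and $D'=e^{i\omega}(\R+c)$. The set $F^n(D')$ lies in finitely many lines making the angle $(n+1)\omega$ with $D$. So there are only countably many connections.

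The two half-disks at $x\in\R$ are sent to half-disks at $e^{i\omega}(x+c+1)$ and $e^{i\omega}(x+c-1)$. By Theorem \ref{thm:jump}, for almost every $x$ we have
$$\one_{A_R}\big(e^{i\omega}(x+c+1)\big)=\one_{A_R}(x)=\one_{A_R}\big(e^{i\omega}(x+c-1)\big).$$
Thus $\one_{A_R}$ is almost everywhere periodic on $D'$. It equals one outside a bounded set, so it equals one almost everywhere on $D'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hyp}]
Extend $T$ by the identity on the interior of $P$. Let $r_i$ be the half-turn about the vertex $v_i$, and let $L_i$ be the geodesic through $v_i$ and $v_{i+1}$.

We first show that almost every point on the rays of $D'$ has an infinite forward orbit. If not, there is an itinerary followed by two points on some $L_i$ whose orbits both end on some $L_j$. The corresponding product $g$ of half-turns satisfies $g(L_i)=L_j$. The word $g$ is non-empty, because the two rays in $L_i$ are disjoint. It is reduced, because an orbit never uses one vertex twice in a row. The first letter applied is neither $r_i$ nor $r_{i+1}$, because the second tangent line from a point of $L_i\sm P$ touches $P$ away from $L_i$.

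The elements $g\,r_ir_{i+1}\,g^{-1}$ and $r_jr_{j+1}$ are translations along $L_j$, so they commute. They therefore have the same axis in the Cayley tree of the free product. The first axis passes through $g$, and its edges are labeled $r_i$ and $r_{i+1}$. The second passes through the identity, and its edges are labeled $r_j$ and $r_{j+1}$. So $i=j$ and $g\in\langle r_i,r_{i+1}\rangle$, a contradiction. In the same way, almost every point on the rays of $D$ has an infinite backward orbit.

Now parameterize $L_i$ by arc length so that the side of $P$ is $[0,\ell]$ and $T$ is undefined on $(-\infty,0)$. For $x>\ell$, the two half-disks at $-x$ are sent to half-disks at $x$ and at $x+2\ell$. By Theorem \ref{thm:jump}, we have $\one_{A_R}(x)=\one_{A_R}(x+2\ell)$ for almost every $x>\ell$. So $A_R$ contains almost every point of the ray $(\ell,\infty)$, as desired.

Finally, the vertex tuples on which a given non-trivial reduced word is the identity form a real-analytic subset of $(\H^2)^n$. This subset is proper. Indeed, the ping-pong lemma applies when the $v_i$ lie on the boundaries of $n$ half-planes with disjoint closures. So the hypothesis fails only on a null set.
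\end{proof}

\section{Construction of the cylinder maps}\label{sect:model}

We return to a Euclidean polygon $P$. A finite orbit segment survives small changes of its starting point. So in questions about crossing annuli we are free to discard countably many lines, and we do so without further comment.

\subsection{Strips}
Let $u_k$, $k\in\Z/2m\Z$, be the unit vectors parallel to sides of $P$, in counterclockwise order. Then $u_{k+m}=-u_k$. Let $S_k$ be the open sector between $u_k$ and $u_{k+1}$. For $u\in S_k$, the function $y\mapsto u\wedge y$ on $P$ attains its minimum at a vertex $a_k$ and its maximum at the vertex $b_k=a_{k+m}$. We have $a_k-a_{k-1}=\ell_ku_k$ with $\ell_k\geq0$ and $\ell_k+\ell_{k+m}>0$. Define $V_k=2(b_k-a_k)$. Then
\begin{equation}\label{eq:V}
V_{k+m}=-V_k\quad\text{and}\quad V_k-V_{k-1}=-2(\ell_k+\ell_{k+m})u_k.
\end{equation}
Set
$$s_k(x)=u_k\wedge(x-a_k),\qquad w_k=s_k(b_k),\qquad\Sigma_k=\{x~:~|s_k(x)|<w_k\}.$$
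Translation by either $V_{k-1}$ or $V_k$ increases $s_k$ by $2w_k$. So the strip $\Sigma_k$ is a fundamental domain for both translations.

On $S_k$ we have $\|x\|=\frac12x\wedge V_k$. The vertices of the unit ball are therefore $p_k=u_k/w_k$. Comparing with \eqref{eq:t}, we get
\begin{equation}\label{eq:p}
p_k\wedge V_k=p_{k+1}\wedge V_k=2\quad\text{and}\quad p_{k+1}-p_k=t_kV_k.
\end{equation}

\subsection{The maps $F_\theta$}
Consider the flat cylinders $C_k=\R^2/\Z V_k$, and let $X$ be their disjoint union. The {\em height} of $x\in C_k$ is $h(x)=\frac12x\wedge V_k$.

Let $D_k\subset C_{k-1}$ and $D_k'\subset C_k$ be the images of the two lines $s_k=0$ and $s_k=w_k$. For $x\in C_{k-1}\sm D_k$, let $\hat x$ be its representative in $\Sigma_k$. Define a bijection $E_k:C_{k-1}\sm D_k\to C_k\sm D'_k$ by
$$E_k(x)=\begin{cases}\hat x&\text{if }s_k(\hat x)>0,\\ \hat x+2\ell_ku_k&\text{if }s_k(\hat x)<0,\end{cases}\pmod{V_k}.$$
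For $\theta=(\theta_0,\ldots,\theta_{m-1})\in\T^m$, set $\theta_{k+m}=\theta_k$. We define a piecewise isometry of $X$ by
$$F_\theta(x)=E_k(x)-\theta_kV_k\quad\text{for $x\in C_{k-1}\sm D_k$.}$$
Its singular sets are $D=\bigcup_kD_k$ and $D'=\bigcup_k(D'_k-\theta_kV_k)$. By \eqref{eq:V}, it changes heights by a uniformly bounded amount.

Let $\sigma_R:X\to X$ be the map which translates each $C_k$ by $Rp_{k+1}$. It increases heights by $R$. The map $E_k$ commutes with translation parallel to $u_k$, so \eqref{eq:p} gives
\begin{equation}\label{eq:shift}
F_\theta\circ\sigma_R=\sigma_R\circ F_{\theta+Rt}.
\end{equation}
In other words, $F_0$ near height $R$ is conjugate to $F_{Rt}$ near height zero. The following lemma identifies $F_0$ with outer billiards.

\begin{lemma}[Pinwheel Lemma]\label{lem:pinwheel}
There is a constant $c_0$ with the following properties.
\begin{enumerate}
\item If $h(x)>c_0$, then $\widehat{F_0(x)}=T^{2i}(\hat x)$ for some $i\geq1$. The points $T^j(\hat x)$ with $0\leq j\leq2i$ all have norm within $c_0$ of $h(x)$.
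\item If $\|y\|>c_0$, then $T^{2i}(y)=\hat x$ for some $i\geq0$ and some $x\in X$. The height $h(x)$ and the norms of the intermediate points are within $c_0$ of $\|y\|$.
\end{enumerate}
The constant is locally uniform among polygons without parallel sides.
\end{lemma}

\begin{proof}
By definition of $T$, we have
$$T(y)=2a_k-y\quad\text{whenever}\quad s_k(y)>0>s_{k+1}(y).$$
This condition says that $y\in a_k+S_k$. Also, if $s_j(v)=0$ then $s_{j+m}(2v-y)=w_j+s_j(y)$. Applying this with $v=a_k$ and $j=k,k+1$ shows that
\begin{equation}\label{eq:T2}
T^2(y)=y+V_k\quad\text{if $s_k(y)>0$ and $s_{k+1}(y)<-w_{k+1}$.}
\end{equation}

Let $x\in C_{k-1}$ have large height. Then $\hat x$ is far out in the direction $u_k$, so $s_{k-1}(\hat x)$ is very positive and $s_{k+1}(\hat x)$ is very negative. If $s_k(\hat x)>0$, then \eqref{eq:T2} applies to $\hat x$. If $s_k(\hat x)<0$, then $T(\hat x)=2a_{k-1}-\hat x$, and this point lies in $b_k+S_{k+m}$. In this case
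$$T^2(\hat x)=\hat x+2(b_k-a_{k-1})=\hat x+2\ell_ku_k+V_k.$$
In both cases $T^2(\hat x)$ represents $E_k(x)$ and satisfies $s_k>0$. By \eqref{eq:T2}, the map $T^2$ now adds $V_k$ repeatedly until the orbit enters $\Sigma_{k+1}$. The entry point is $\widehat{F_0(x)}$.

The points visited by $T^2$ after the first step lie on a line parallel to $V_k$, within bounded distance of $S_k$. So their norms equal $h(x)+O(1)$. Since $\|T(y)\|=\|y\|+O(1)$, this proves (1). For (2), a distant point $y\in a_k+S_k$ either lies in $\Sigma_{k+1}$ or is carried there by \eqref{eq:T2}, and the same estimate applies.
\end{proof}

\section{Crossing annuli}\label{sect:cross}

Let $G\subset\R^2$ be the countable group generated by the vertices of $P$. We define linear functionals on $\R^m$ by
$$\eta_k(\theta)=u_k\wedge\sum_{j=k}^{k+m-1}\theta_jV_j.$$
They satisfy $\eta_{k+m}=\eta_k$. We call $\theta\in\T^m$ {\em non-resonant} if $\eta_k(\theta)\notin u_k\wedge G$ for at least one $k$. Since $V_j\in G$, this does not depend on the lift of $\theta$ to $\R^m$. The goal of this section is the following.

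\begin{proposition}[Crossing]\label{prop:cross}
If $\theta$ is non-resonant, then for every $H>0$ some orbit of $F_\theta$ meets both $\{h<0\}$ and $\{h>H\}$.
\end{proposition}

To use this, we need a supply of non-resonant parameters.

\begin{lemma}\label{lem:kernel}
If $\theta\in\R^m$ and $\eta_k(\theta)=0$ for all $k$, then $\theta$ is a multiple of $t$.
\end{lemma}

\begin{proof}
Let $q_k=-\frac12\sum_{j=k}^{k+m-1}\theta_jV_j$. Then $q_{k+1}-q_k=\theta_kV_k$, and by hypothesis $q_k=c_kp_k$ for some $c_k\in\R$. Taking the determinant with $V_k$ and using \eqref{eq:p} gives $c_{k+1}=c_k$. So $\theta_k=ct_k$, where $c$ is the common value.
\end{proof}

\subsection{The stability dichotomy}

\begin{proof}[Proof of Theorem \ref{thm:main} given Proposition \ref{prop:cross}]
We begin with statement (2). Let $Y\subset\T^m$ be the closure of the line $\{Rt~:~R\in\R\}$. Because $P$ is not quasi-rational, $Y$ is a torus of dimension at least two. By Lemma \ref{lem:kernel}, some $\eta_k$ is non-zero on its tangent space. Since $u_k\wedge G$ is countable, almost every $\theta\in Y$ is non-resonant.

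Fix $H$. Let $O$ be the set of $\theta\in Y$ for which some orbit of $F_\theta$ meets both $\{h<0\}$ and $\{h>H\}$. The set $O$ is open, because a finite orbit segment varies continuously with $\theta$. It has full measure by Proposition \ref{prop:cross}. The line $Rt$ equidistributes in $Y$, so $\{R>0~:~Rt\in O\}$ has density one.

If $Rt\in O$, then by \eqref{eq:shift} some orbit segment of $F_0$ joins $\{h<R\}$ and $\{h>R+H\}$. On a shortest such segment, all heights are at least $R-O(1)$. For large $R$, Lemma \ref{lem:pinwheel} turns this segment into an orbit of $T$ crossing the annulus $[R+c_0,R+H-c_0]$. As $H$ was arbitrary, statement (2) follows.

For statement (1) we use the classical necklace. Let $N_k\subset C_k$ be the image of $P\cup(2a_k-P)$. This set contains the closed geodesic through $a_k$ and $b_k$, so it separates the two ends of $C_k$. Let $A_k$ be the component of $C_k\sm N_k$ containing the lower end. Every line parallel to $u_k$ or to $u_{k+1}$ meets $N_k$ in a single compact interval, and meets $A_k$ in the ray preceding this interval.

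The half-strip $0<s_k<w_k$ contains the interior of $P$, and $E_k$ acts on it as the identity. On the half-strip $-w_k<s_k<0$, the map $E_k$ acts as the translation parallel to $u_k$ which carries $2a_{k-1}-P$ to $2a_k-P$. So $E_k$ carries $A_{k-1}\sm D_k$ to $A_k\sm D'_k$, and $A=\bigcup_kA_k$ is invariant under $F_0$.

If $P$ is quasi-rational, choose $Q>0$ with $Qt\in\Z^m$. By \eqref{eq:shift}, all the sets $\sigma_{jQ}(A)$ with $j\in\Z$ are invariant. So heights vary by a uniformly bounded amount along orbits of $F_0$. By Lemma \ref{lem:pinwheel}, once an orbit of $T$ has sufficiently large norm, its norm varies by a uniformly bounded amount from then on. Since a single step changes the norm by $O(1)$, statement (1) follows.
\end{proof}

\subsection{Proof of the Crossing Proposition}
Fix $\theta$, and fix $k$ with $\eta_k(\theta)\notin u_k\wedge G$. Suppose the proposition fails for some $H$. Let $A$ be the union of the orbits of $F_\theta$ which meet $\{h<0\}$. This set is open and invariant, and
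\begin{equation}\label{eq:barrier}
\{h<0\}\subset A\subset\{h\leq H\}.
\end{equation}
So Theorem \ref{thm:jump} applies, with $B=\{h<-1\}$.

On lines parallel to $u_k$, we give the label $+$ to the side where $s_k$ is larger, and we set $\Delta=\chi^+-\chi^-$. By \eqref{eq:barrier}, the function $\Delta$ has bounded support on each such line. Write $D''_j=D'_j-\theta_jV_j$ for the part of $D'$ in $C_j$. We will compute the difference between the integrals of $\Delta$ over $D''_k$ and over $D_k$ in two ways. The two answers contradict each other, which proves the proposition.

\begin{lemma}[Shearing creates jumps]\label{lem:shear}
We have $\int_{D''_k}\Delta-\int_{D_k}\Delta=-2(\ell_k+\ell_{k+m})\neq0$.
\end{lemma}

\begin{proof}
Write $u=u_k$ and $w=w_k$. Let $\mathcal A\subset\R^2$ be the preimage of $A\cap C_{k-1}$. Parameterize each line $\{s_k=s\}$ by $r=u\cdot x$. Using the functions $\chi^\pm$ of $\mathcal A$ on this line, define
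$$\Lambda^\pm(s)=\int_\R\big(\chi^\pm-\one_{\{r<0\}}\big)\,dr.$$
These numbers are finite by \eqref{eq:barrier}. The set $\mathcal A$ is invariant under translation by $V_{k-1}$, so $\Lambda^+(w)=\Lambda^+(-w)+u\cdot V_{k-1}$. Therefore
\begin{align*}
\int_{D_k}\Delta&=\Lambda^+(0)-\Lambda^-(0)+\Lambda^+(w)-\Lambda^-(w)\\
&=\big[\Lambda^+(0)-\Lambda^-(w)\big]+\big[\Lambda^+(-w)-\Lambda^-(0)\big]+u\cdot V_{k-1}.
\end{align*}
The first bracket depends only on the part of $\mathcal A$ in the half-strip $0<s_k<w$. The second depends only on the part in $-w<s_k<0$, and it does not change when this part is translated parallel to $u$.

Now let $\mathcal A'$ be the preimage of $(A\cap C_k)+\theta_kV_k$. The same formula computes $\int_{D''_k}\Delta$, with $\mathcal A'$ and $V_k$ in place of $\mathcal A$ and $V_{k-1}$. By invariance of $A$, the set $\mathcal A'$ agrees with $\mathcal A$ in the first half-strip and with $\mathcal A+2\ell_ku$ in the second. So both brackets are unchanged. The difference of the two integrals is $u\cdot(V_k-V_{k-1})$, and we conclude by \eqref{eq:V}.
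\end{proof}

\begin{lemma}[Connections conserve jumps]\label{lem:conserve}
We have $\int_{D''_k}\Delta=\int_{D_k}\Delta$.
\end{lemma}

\begin{proof}
We first determine which connections can start on $D''_k$ or end on $D_k$. The map $F_\theta$ is a piecewise translation, so it preserves the directions of lines. If $u_i$ and $u_j$ are not parallel, there are therefore only countably many connections from $D''_i$ to $D_j$. We may ignore these.

We claim there is no connection from $D''_k$ to $D_{k+m}$, and none from $D''_{k+m}$ to $D_k$. Consider one of the first kind, and lift it to the plane. Every lift of $D'_k$ or of $D_{k+m}$ lies in $G+\R u_k$. The step from $C_{j-1}$ to $C_j$ lifts to a translation by an element of $G-\theta_jV_j$. The connection starts in $C_k$ and ends in $C_{k+\nu m-1}$ for an odd integer $\nu\geq1$, where we count indices in $\Z$. Comparing its two endpoints gives
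$$u_k\wedge\sum_{j=k}^{k+\nu m-1}\theta_jV_j\in u_k\wedge G.$$
Consecutive blocks of $m$ terms in this sum cancel, since $\theta_{j+m}V_{j+m}=-\theta_jV_j$. Because $\nu$ is odd, the left side equals $\eta_k(\theta)$. This contradicts the choice of $k$. The second kind is excluded in the same way, since $\eta_{k+m}=\eta_k$.

Let $Z''\subset D''_k$ and $Z\subset D_k$ be the sets of initial and final points of connections from $D''_k$ to $D_k$. We have shown that almost every point of $D''_k\sm Z''$ has an infinite forward orbit, and that almost every point of $D_k\sm Z$ has an infinite backward orbit. By Theorem \ref{thm:jump}, $\Delta$ vanishes almost everywhere on both sets.

Following connections gives a bijection $Z''\to Z$. Near each point of $Z''$, the relevant power of $F_\theta$ is a translation which respects $A$. So this bijection preserves arc length and preserves $\Delta$. The two integrals agree.
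\end{proof}

\begin{remark}\label{rem:obstruction}
Outer billiards itself corresponds to the parameters $\theta=Rt$, all of which are resonant. This is why we pass to the closure of this line, and why the orbit we find depends on $H$. The argument above does show that any open invariant set of $F_0$ satisfying \eqref{eq:barrier} at some range of heights must jump along connections from $D'_k$ to $D_{k+m}$ or from $D'_{k+m}$ to $D_k$, for every $k$. We do not know whether such connections can be excluded at large heights for a typical polygon.
\end{remark}

\section{Generic polygons}\label{sect:generic}

For a polygon with rational vertices, Proposition \ref{prop:cross} produces orbits which drift at a linear rate. We will show that nearby polygons have orbits which follow these for a long time.

\begin{lemma}[Drifting orbits]\label{lem:drift}
Suppose $P$ has rational vertices and $\theta$ is non-resonant. Then there are $Q>0$ with $Qt\in\Z^m$, a point $x\in C_0$, and integers $\nu\geq1$ and $j\neq0$ such that
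$$F_\theta^{2m\nu}(x)=\sigma_{jQ}(x).$$
\end{lemma}

\begin{proof}
The group $G$ is a lattice of rational vectors, and the $p_k$ and $t_k$ are rational. Choose $Q>0$ with $Qt\in\Z^m$ and $Qp_1\in G$. Then $G/\langle V_0,Qp_1\rangle$ is finite, say of order $M$. Because $\sum_{k=1}^{2m}\theta_kV_k=0$, the map $F_\theta^{2m}$ moves points of $C_0$ by elements of $G$.

By Proposition \ref{prop:cross}, there are arbitrarily long orbit segments of $F_\theta$ without repeated points. Take one which visits $C_0$ more than $M$ times. Two of these visits differ by a non-zero multiple of $Qp_1$ modulo $V_0$, which is the claim.
\end{proof}

Let $\mathcal P_n\subset\R^{2n}$ be the connected open set of convex $n$-gons with counterclockwise labeled vertices. A {\em chamber} is a component of the dense open subset of polygons without parallel sides. On each chamber $m=n$, and $t$ is a real-analytic function of the polygon.

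\begin{lemma}\label{lem:nonconstant}
If $n\geq4$, then on each chamber the projective class of $t$ has non-zero derivative on an open dense set.
\end{lemma}

\begin{proof}
By analyticity it suffices to show that this class is not constant. The space $\mathcal P_n$ is connected and contains polygons with parallel sides. So every chamber has such a polygon on its boundary. As we approach it, the smallest of the numbers $t_k=(u_k\wedge u_{k+1})/(2w_kw_{k+1})$ tends to zero. Their sum is half the area of the unit ball, and does not tend to zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
For each integer $L$, let $\mathcal G_L\subset\mathcal P_n$ be the set of polygons for which some annulus $[R,R+\phi(R)]$ with $R\geq L$ is crossed by an orbit. This set is open. By the Baire Category Theorem, it suffices to show that it is dense.

By Lemma \ref{lem:nonconstant}, any non-empty open subset of $\mathcal P_n$ contains a polygon $P_0$ with rational vertices and no parallel sides, together with a smooth path $P_\epsilon$ for which
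$$\dot t=\tfrac{d}{d\epsilon}t(P_\epsilon)\big|_{\epsilon=0}$$
is not a multiple of $t(P_0)$. By Lemma \ref{lem:kernel}, we can choose $\rho>0$ so that $\theta=\rho\dot t$ is non-resonant for $P_0$. Take $Q$, $x$, $\nu$ and $j$ from Lemma \ref{lem:drift}, and regard $x$ as a point of the plane.

The itinerary of the first $2m\nu$ steps is constant on a neighborhood $\mathcal U$ of the triple $(P_0,\theta,x)$. The terms $\theta_kV_k$ cancel over full revolutions. So for $(P,\theta',x')\in\mathcal U$, the maps associated with $P$ satisfy
\begin{equation}\label{eq:tau}
F_{\theta'}^{2m\nu}(x')=\sigma_{jQ}\big(x'+\tau(P)\big).
\end{equation}
Here $\tau(P)$ is a fixed integer combination of the vertices of $P$, minus $jQp_1(P)$. In particular $\tau$ is smooth, and with the appropriate choice of representative $\tau(P_0)=0$.

For small $\epsilon>0$ and integers $0\leq i\leq1/\epsilon$, define
$$R_i=Q\left\lfloor\frac{\rho}{Q\epsilon}\right\rfloor+ijQ,\qquad x_i=x+i\,\tau(P_\epsilon),\qquad\theta^{(i)}=R_i\big(t(P_\epsilon)-t(P_0)\big).$$
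Since $Q\,t(P_0)\in\Z^m$, we have $\theta^{(i)}\equiv R_i\,t(P_\epsilon)$ modulo $\Z^m$. Also
$$x_i=x+O(i\epsilon)\quad\text{and}\quad\theta^{(i)}=\theta+O\big((i+1)\epsilon\big).$$
So there is a constant $c\in(0,1)$ such that $(P_\epsilon,\theta^{(i)},x_i)\in\mathcal U$ for all small $\epsilon$ and all $i\leq c/\epsilon$. We may assume $c|j|Q<\rho/2$. For these $i$, equations \eqref{eq:shift} and \eqref{eq:tau} show that the map $F_0$ associated with $P_\epsilon$ satisfies
$$F_0^{2m\nu}\big(\sigma_{R_i}(x_i)\big)=\sigma_{R_{i+1}}(x_{i+1}).$$

The $i$-th point of this orbit has height $R_i+O(1)$, and the heights in between differ from these by $O(1)$. So the whole segment has height comparable to $1/\epsilon$, and its height changes by $c|j|Q/\epsilon+O(1)$. By Lemma \ref{lem:pinwheel}, outer billiards about $P_\epsilon$ has an orbit crossing an annulus $[R,(1+c')R]$. Here $c'>0$ is independent of $\epsilon$, and $R\to\infty$ as $\epsilon\to0$. Since $\phi(R)/R\to0$, we have $P_\epsilon\in\mathcal G_L$ for all sufficiently small $\epsilon>0$.
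\end{proof}

\end{document}
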